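\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathcal C}
\def\tC{\tilde{\mathcal C}}
\def\pl{\pi_L}
\def\pr{\pi_R}
\def\h{\mathfrak h}
\def\la{\lambda}
\def\La{\Lambda}
\def\eps{\varepsilon}
\def\Op{\mathrm{Op}}
\def\op{\mathrm{op}}
\def\ad{\mathrm{ad}}
\def\ls{\lesssim}

\begin{document}

\title{Fourier integral operators of corank one: open umbrellas and sharp Sobolev estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Felea and Greenleaf showed that flat two-sided cusps in three dimensions give rise to normal operators associated with the diagonal and an open umbrella. We prove that, in any dimension, the umbrella appears exactly when the right projection has a cusp, whatever the left projection does. We also obtain sharp Sobolev estimates for the resulting operators. These follow from a general bound: a corank one Fourier integral operator whose projections have types $l$ and $r$ loses at most $\frac12(1+\frac1l+\frac1r)^{-1}$ derivatives. This proves a conjecture of Greenleaf and Seeger. For every corank one relation we determine the exact loss, apart from the endpoint.
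\end{abstract}

\section{Introduction}

Let $\C\subset(T^*X\setminus0)\times(T^*Y\setminus0)$ be a canonical relation, $\dim X=\dim Y=n\ge2$, with projections $\pl,\pr$. When these are singular, the composition $B^*A$ of two Fourier integral operators (FIOs) associated with $\C$ may leave the class of FIOs, and $A$ itself loses derivatives. For two-sided folds the composition was described in \cite{N,F}. Felea and Greenleaf \cite{FG} treated \emph{flat two-sided cusps} with $n=3$. Here both projections are cusps, the two cusp sets coincide, and their images are involutive and nonradial. They showed that $B^*A$ belongs to a class $I^{m+m'}(\Delta\cup\tC)$, where $\Delta$ is the diagonal and $\tC$ is an open umbrella. They noted that flatness is nongeneric, and asked for Sobolev estimates for this class. A fold/cusp geometry from radar imaging was later treated by Felea and Nolan \cite{FN}.

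In this paper we remove flatness, the restriction on the dimension, and the cusp condition on $\pl$, and we prove the Sobolev estimates. We work near a point $c^0\in\C$ where the projections have corank one. Call $\kappa$ \emph{admissible} if every $A\in I^m(X,Y;\C)$ microsupported near $c^0$ maps $H^s_{comp}$ to $H^{s-m-\kappa}_{loc}$ for all $s$. The remaining terminology is recalled in Sec.~\ref{sec sing}, and the class $I^\mu(\Delta\cup\tC)$ is defined in Sec.~\ref{sec gfio}.

\begin{theorem}\label{thm comp}
Suppose that $\pr$ drops rank simply at $c^0$ and that the canonical one-form does not vanish on $T_{c^0}\C$. Then, near $c^0$:

(i) $\C^t\circ\C\subset\Delta\cup\tC$, where $\tC$ is the image of an isotropic map $\iota$ from a $2n$-manifold containing $\Sigma_1=\iota^{-1}(\Delta)$ as a hypersurface. The singular set of $\iota$ is $\Sigma_{1,1}(\pr)$. At a point of this set, $\iota$ is an open umbrella if and only if $\pr$ has a cusp.

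(ii) If $A\in I^m(X,Y;\C)$ and $B\in I^{m'}(X,Y;\C)$, then $B^*A\in I^{m+m'}(\Delta\cup\tC)$.

(iii) Every $G\in I^\mu(\Delta\cup\tC)$ has order $\mu$ on both $\Delta\setminus\tC$ and $\tC\setminus\Delta$. It maps $H^s_{comp}$ to $H_{loc}^{s-\mu-2\kappa}$ for every admissible $\kappa$.
\end{theorem}

The condition on the one-form follows from the nonradiality assumed in \cite{FG}. The main work lies in finding the admissible $\kappa$.

\begin{theorem}\label{thm sob}
Suppose only that the projections have corank one at $c^0$.

(i) If $\pl$ has type $\le l$ and $\pr$ has type $\le r$, where $1\le l,r\le\infty$, then
\[
\kappa=\frac12\Big(1+\frac1l+\frac1r\Big)^{-1}
\]
is admissible. This is best possible for every pair $(l,r)$.

(ii) Let $d$ be the Newton distance of $\C$ at $c^0$. Every $\kappa>\frac12-\frac1{2d}$ is admissible. If $\kappa<\frac12-\frac1{2d}$, the estimate fails for every $A$ which is elliptic at $c^0$.
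\end{theorem}

Thus, if $\pr$ is a cusp and $\pl$ has type $l$, operators associated with $\Delta\cup\tC$ lose at most $2l/(3l+2)$ derivatives. For every two-sided cusp, flat or not, the exact loss is $1/2$.

Part (i) was known for $(l,r)=(1,1)$ \cite{MT}, $(1,\infty)$ \cite{GS1}, $(1,r)$ \cite{Co} and $(2,2)$ \cite{CC,GS3}. With a simple drop in rank it was also known for $(2,\infty)$ \cite{GS2} and $(3,\infty)$ \cite{GS3}. See \cite{Cu} for certain averaging operators of higher type. Greenleaf and Seeger \cite{GS3} conjectured the case $(r,\infty)$ for Morin singularities, and list $r\ge4$ as open in \cite{GS4}. They also conjectured that variable coefficient averages over nondegenerate curves in $\R^n$ gain $1/n$ derivatives, and that X-ray transforms for well-curved line complexes gain $1/(2n-2)$ \cite[\S2.3]{GS4}. These are operators of order $-\frac12$ with types $(n-2,n-2)$ and $(\infty,n-2)$, so both statements follow from (i). Our proof applies equally to oscillatory integral operators with nonhomogeneous phases.

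The upper bound in (ii) is due to Seeger when $n=2$ (\cite{S}, \cite[Thm.~3.1]{GS4}). For oscillatory integral operators on the line it is known with the endpoint \cite{PS,Ry,Gr}. We do not decide whether $\frac12-\frac1{2d}$ itself is admissible when it is smaller than the value in (i).

Sec.~\ref{sec sing} contains the singularity theory and a model example. In Sec.~\ref{sec seis} we apply the theorems to seismic inversion with caustics of any type $A_{k+1}$. Theorem \ref{thm comp} is proved in Sec.~\ref{sec comp}, and Theorem \ref{thm sob} in Sec.~\ref{sec sob}. The latter proof encodes the operator by two covariant derivatives and localizes all their commutators at once. The use of a free nilpotent algebra goes back to \cite{RS,CNSW}. The induction on scales is in the spirit of \cite{BG}, whose method was applied to other degenerate operators in \cite{Xu}. The passage from two-sided to one-sided conditions by $TT^*$ is an idea from \cite{GS1,GS2}.

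\section{Singularity classes and open umbrellas}\label{sec sing}

\subsection{Types and a model}

Let $f$ be a map of corank $\le1$ between manifolds of equal dimension, and let $h=\det df$. A \emph{kernel field} is a nonvanishing vector field $V$ such that $df(V)$ is divisible by $h$. Any other kernel field has the form $uV+hW$. The map has \emph{type} $r$ at a point if $V^rh$ is the first of $h,Vh,V^2h,\dots$ not to vanish there. ``Type $\le\infty$'' is no condition. Put $\Sigma_1=\{h=0\}$ and $\Sigma_{1,1}=\{h=Vh=0\}$. We say $f$ \emph{drops rank simply} if $dh\ne0$ on $\Sigma_1$. In that case the points of type 1 are folds and those of type 2 are cusps. A Morin singularity $S_{1_r,0}$ has type $r$.

The determinants of $d\pl$ and $d\pr$ agree up to a nonvanishing factor, so we write $h$ for either. Let $V_L,V_R$ be kernel fields. Consider the points $(j+1,k+1)$ for which some product of $j$ factors $V_R$ and $k$ factors $V_L$, applied to $h$, is nonzero at $c^0$. The \emph{Newton polygon} is the convex hull of the upper right quadrants with these corners. It does not depend on the choice of $h,V_L,V_R$ (cf.\ \cite[\S\S2.5, 3]{GS4}). The \emph{Newton distance} is the least $d$ such that $(d,d)$ lies in the polygon, with $d=\infty$ if the polygon is empty.

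As a model, take $x=(x',s)$, $y=(y',t)$, $n\ge3$, and the phase
\[
(x'-y')\cdot\theta+(s^{r+1}t+st^{l+1})\theta_{n-1}+st\,\theta_1
\]
near $s=t=0$, $\theta=(0,\dots,0,1)$. A monomial with infinite exponent is omitted. Here $h=((r+1)s^r+(l+1)t^l)\theta_{n-1}+\theta_1$, and $V_R,V_L$ act on functions of $(s,t,\theta)$ as $\partial_s,\partial_t$. So the types are $l,r$, and $\frac12-\frac1{2d}=\frac12(1+\frac1l+\frac1r)^{-1}$. The sharpness in Theorem \ref{thm sob}(i) therefore follows from part (ii). For $n=2$, omit the last term of the phase.

\subsection{Open umbrellas}

A germ $\iota$ from $\R^m$ to a symplectic manifold of dimension $2m$ is an \emph{open umbrella} \cite{Gi} if, in suitable coordinates $(q,\tau)$ on $\R^{m-1}\times\R$ and Darboux coordinates $(q,u;p,v)$, it is given by
\[
u=\tau^2,\qquad v=q_1\tau,\qquad p=(\tfrac23\tau^3,0,\dots,0).
\]
This implies the conditions of \cite[Def.~2.2]{FG}. The next lemma is a form of Givental's normal form theorem.

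\begin{lemma}\label{lem ou}
Let $\iota$ be isotropic, and let $V$ be a vector field such that $V(0)\ne0$ spans $\ker d\iota(0)$. Then $\iota$ is an open umbrella if and only if $\omega(eV\iota,V^2\iota)\neq0$ at $0$ for some tangent vector $e$.
\end{lemma}

\begin{proof}
Let $E$ be the range of $d\iota(0)$. Differentiating $\omega(V\iota,d\iota\,\cdot)=0$ shows that $eV\iota\in E^\omega$. Its class modulo $E$ is independent of the coordinates, and of $V$ up to a factor. So the condition is invariant, and it holds for the model.

Conversely, choose coordinates in which $E$ is the $q$-space and $\iota(q,\tau)=(q,u;p,v)$. After a linear symplectic change in $(u,v)$, the condition reads $u_{\tau\tau}>0$, $v_{\tau\tau}=0$, $d_qv_\tau\ne0$ at $0$. By the Morse lemma and a change of the base variables $(q,u)$, we may take $u=\tau^2$.

Write $\iota^*(p\,dq+v\,du)=dg$. Since $g_\tau=2\tau v$, Whitney's theorem on even functions gives $g=g_0(q,\tau^2)+\frac23\tau^3w(q,\tau^2)$ with $w(q,0)=v_\tau(q,0)$. Subtract $dg_0$ from the covector, and use $w(q,u)$ as the first $q$ coordinate. Then $g=\frac23q_1\tau^3$, and this determines $p$ and $v$.
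\end{proof}

\section{Linearized seismic inversion with higher caustics}\label{sec seis}

We use the single source setting of \cite{N} and \cite[Sec.~3]{FG}, with background speed $\mathsf c(x)$, no grazing rays and no forward scattering. The incident rays form a Lagrangian $\La_s\ni w\mapsto(x(w),p(w))$, with $|p|=1/\mathsf c$ and travel time $T$ satisfying $dT=p\cdot dx$. The canonical relation of the linearized forward operator $F$ is parametrized by $w$ and the covector $\zeta$ of the scattered ray. Up to sign,
\[
\pr(w,\zeta)=\big(x,\ \zeta-\mathsf c(x)|\zeta|p\big),
\]
while $\pl$ is a smooth function of $(x(w),T(w),\zeta)$. The absence of forward scattering means that $\mathsf c\,p\cdot\zeta\ne|\zeta|$.

Suppose that $w\mapsto x(w)$ has an $A_{k+1}$ caustic, so that it drops rank simply and has type $k$. Let $V$ be its kernel field. The $\zeta$-Jacobian of $\zeta-\mathsf c|\zeta|p$ is $1-\mathsf c\,p\cdot\zeta/|\zeta|\neq0$. Hence we can take $h=\det(dx/dw)$, and $V_R$ equal to $V$ plus a field in the $\zeta$ directions. Since $dT(V)=p\cdot dx(V)$, we can take $V_L=V$.

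Both fields act as $V$ on functions of $w$, so $l=r=k$ and $d=(k+2)/2$. The canonical one-form is nonzero along the incident ray, because $(\zeta-\mathsf c|\zeta|p)\cdot p\ne0$. Thus Theorems \ref{thm comp} and \ref{thm sob} apply. Where it is elliptic, $F$ loses exactly $k/(2k+4)$ derivatives, which is $3/10$ at a swallowtail. The artifact in $F^*F$ has the same order as the image for every $k$, and it is an open umbrella exactly at the cusp points.

\section{Weak normal forms and composition}\label{sec comp}

\subsection{The phase function}

Assume the hypotheses of Theorem \ref{thm comp}, and write $x=(x_1,x')$ and so on. At $c^0$, the range of $d\pl$ is the symplectic orthogonal of a line, and so is the range of $d\pr$. These lines are orthogonal to the radial vectors. They are not radial, by the condition on the one-form.

By the homogeneous Darboux theorem \cite[\S21.1]{H}, we may assume that $T_{c^0}\C$ is the product of $\{d\xi_1=d\eta_1=0\}$ with the graph of a linear symplectic map in the primed variables, and that $\xi'\ne0$. After a change of the $x'$ coordinates \cite[Thm.~21.2.16]{H}, $(\xi',y')$ are coordinates on this graph. Then $(x_1,y,\xi')$ are coordinates on $\C$. Expressing $x'\cdot\xi'$ in them as $S(x_1,y,\xi')$, we find that $\C$ is parametrized by
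\[
x'\cdot\theta-S(x_1,y,\theta),\qquad \det S_{y'\theta}\ne0 .
\]
As in \cite{FG}, we conjugate by unitary FIOs to realize these transformations.

Modulo smoothing operators, $A$ and $B$ have amplitudes $a\in S^{m+1/2}$ and $b\in S^{m'+1/2}$ depending only on $(x_1,y,\theta)$. By Plancherel's theorem in $x'$, the kernel of $B^*A$ is a constant times
\begin{equation}\label{BA}
\int e^{i(S(\sigma,y,\theta)-S(\sigma,z,\theta))}\,\overline{b(\sigma,y,\theta)}\,a(\sigma,z,\theta)\,d\sigma\,d\theta .
\end{equation}
Write the phase as $(y-z)\cdot\Xi$, where $\Xi$ is the mean of $S_y$ over the segment from $z$ to $y$. We may use $\eta'=\Xi'$ in place of $\theta$, and the phase becomes
\begin{equation}\label{phase}
\varphi=(y'-z')\cdot\eta'+(y_1-z_1)\,\psi(y,z,\sigma,\eta').
\end{equation}
On $y=z$, the map $(y,\sigma,\eta')\mapsto(y,\psi,\eta')$ is $\pr$.

\subsection{The artifact}

Put $\rho=y_1-z_1$ and $H=\psi_\sigma$. The set $M=\{\varphi_{\eta'}=0\}$ is a manifold with coordinates $(y,\rho,\varphi_{y'},\sigma)$. Let $\partial$ be the $\sigma$-derivative in these coordinates, and let $j=(y,\varphi_y;z,-\varphi_z)$ on $M$. The hypersurface $M_0=\{\rho=0\}$ is identified with $\C$. On it, $j=(\pr,\pr)$, $H=h$ and $\partial=V_R$.

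By (\ref{BA}), $\C^t\circ\C$ is the image under $j$ of the critical set $\{\rho H=0\}\subset M$. Since $dh\ne0$, this set is the transverse union of $M_0$ and $D=\{H=0\}$, which meet in $\Sigma_1$. Let $\iota=j|_D$ and $\tC=\iota(D)$. The canonical one-form pulls back under $j$ to $d\varphi-\rho H\,d\sigma$, so
\begin{equation}\label{form}
j^*\omega=-d(\rho H)\wedge d\sigma ,
\end{equation}
and $\iota$ is isotropic.

Off $M_0$ the phase is nondegenerate, so $\iota$ is an immersion there. Every coordinate except $\sigma$ is a function of $j$, so $\ker dj\subset\R\partial$. On $M_0$, $\partial j$ is divisible by $H$. Hence $\iota$ is singular exactly on $\{\rho=H=\partial H=0\}=\Sigma_{1,1}(\pr)$.

Near a point of this set, choose a field $W$ tangent to $M_0$ with $WH=1$. Put $V=\partial-(\partial H)W$, which is tangent to both $D$ and $M_0$. On $\Sigma_1$ we have $V\iota=-(\partial H)Wj$. So at our point
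\[
V^2\iota=-(\partial^2H)\,Wj .
\]
If $\partial^2H=0$, Lemma \ref{lem ou} shows that $\iota$ is not an open umbrella.

If $\partial^2H\ne0$, then $D'=\{H=\partial H=0\}$ is a manifold transverse to $M_0$. On $D'$ we have $V\iota=\partial j$, and (\ref{form}) gives $\omega(V\iota,Wj)=\rho$. Differentiating along a vector $e$ tangent to $D'$ with $e\rho=1$, we get $\omega(eV\iota,V^2\iota)=-\partial^2H\neq0$. So $\iota$ is an open umbrella, and Theorem \ref{thm comp}(i) is proved.

\subsection{Generalized Fourier integral operators}\label{sec gfio}

Following \cite[Sec.~5.1]{FG}, where the phase also has the shape (\ref{phase}), we let $I^\mu(\Delta\cup\tC)$ consist of the operators with kernels
\[
\int e^{i\varphi}c(y,z,\sigma,\eta')\,d\sigma\,d\eta',\qquad c\in S^{\mu+1},
\]
modulo smooth kernels. Here $c$ has small conic support. The shift in order disappears if $\sigma|\eta'|$ is used as a phase variable. Theorem \ref{thm comp}(ii) is now (\ref{BA}).

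The wave front relation of such an operator $G$ lies in $\Delta\cup\tC$. Away from $\Sigma_1$ the phase is nondegenerate, so $G$ has order $\mu$ on both pieces. Since $\varphi_\sigma=\rho H$, its principal symbols contain the factors $|H|^{-1/2}$ on $M_0$ and $|\rho|^{-1/2}$ on $D$, as in the flat case.

To prove the estimate, return to the variable $\theta$ and expand $c$ in a Fourier series in $z$:
\[
c=\sum_k c_k(\sigma,y,\theta)\,a(\sigma,z,\theta)\,e^{ik\cdot z}.
\]
Here $a\in S^0$ is a fixed cutoff and the $c_k$ decrease rapidly in $S^{\mu+1}$. By (\ref{BA}), $G=\sum_kB_k^*A\,e^{ik\cdot z}$, with $A\in I^{-1/2}(\C)$ and $B_k$ rapidly decreasing in $I^{\mu+1/2}(\C)$. Each of the two factors loses $\kappa$ derivatives, and multiplication by $e^{ik\cdot z}$ has polynomially growing norm on $H^s$. This proves Theorem \ref{thm comp}(iii).

\section{Sobolev estimates}\label{sec sob}

\subsection{Reduction to two covariant derivatives}\label{sec red}

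Let $\mathcal H$ be a Hilbert space with norm $|\cdot|$, and let $Q=[0,1]^2$. A \emph{field} is a function on $Q$ whose values are bounded operators on $\mathcal H$. For fields, $O(\cdot)$ refers to the supremum of the operator norm. Let
\[
\nabla_1=\partial_s+G_1,\qquad\nabla_2=\partial_t+G_2,
\]
where $G_1,G_2$ are smooth skew-adjoint fields. Conjugating by a unitary field, we can make either one of them vanish.

For a rectangle $R=I\times J\subset Q$ with sides $\alpha,\beta$, and a field $A$, put
\begin{multline*}
\|A\|_R=\sup\Big\{\Big|\iint_R\langle Af,g\rangle\Big|:\ \nabla_1f=\nabla_2g=0,\\
\int_J|f|^2dt=\int_I|g|^2ds=1\Big\}.
\end{multline*}
This increases with $R$ and is at most $|R|^{1/2}\sup\|A\|$. For arbitrary $f,g$ we have, with $L^2(R)$ norms,
\begin{equation}\label{ftc}
\Big|\iint_R\langle Af,g\rangle\Big|\le|R|^{-1/2}\|A\|_R\,(\|f\|+\alpha\|\nabla_1f\|)(\|g\|+\beta\|\nabla_2g\|).
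\end{equation}
Indeed, if $R=Q$ and $\nabla_1=\partial_s$, then
\[
f(s,t)=\int_0^1\big(f(s',t)+(s'-1_{s<s'})\nabla_1f(s',t)\big)\,ds'.
\]
Expand $g$ in the same way, and note that scalar functions of $s$ commute with $\nabla_2$, and those of $t$ with $\nabla_1$. In particular,
\begin{equation}\label{mult}
\|AB\|_R\le\|A\|_R\,\big(\sup\|B\|+\alpha\sup\|[\nabla_1,B]\|\big),
\end{equation}
and there is a similar bound for $BA$ involving $\nabla_2$.

In the free Lie algebra on $e_1,e_2$, a \emph{word} is $\Omega=[e_1,e_2]$, or $[e_i,Z]$ with $Z$ a word. The words span the commutator ideal. A word has a bidegree $(j,k)$, with $j,k\ge1$, and length $j+k$. Substituting $\nabla_i$ for $e_i$ turns each $Z$ in the commutator ideal into a skew-adjoint field $\hat Z$. For a finite set $\mathcal W$ of words, $d(\mathcal W)$ is the Newton distance of their bidegrees.

A \emph{cutoff} is a field $\chi$ such that $\chi$, $[\nabla_i,\chi]$ and $[\hat Z,\chi]$ are $O(1)$, for every word $Z$. A word is \emph{elliptic on $\chi$ at level $\nu$} if, for one choice of sign and a fixed $c>0$,
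\[
\chi\,1_{(-\infty,c\nu]}(\pm i\hat Z)=O(1/\nu).
\]
It is then elliptic at all lower levels. Implicit constants may depend on finitely many of the constants in such hypotheses, but not otherwise on $\mathcal H,G_1,G_2$.

Rescaling $R$ to $Q$ replaces $\hat Z$ by $\hat Z^R=\alpha^j\beta^k\hat Z$ and divides $\|A\|_R$ by $|R|^{1/2}$. It preserves cutoffs, with the same constants, and changes the level $\nu$ to $\alpha^j\beta^k\nu$.

\begin{proposition}\label{prop main}
Let $\la\ge1$. Suppose that $\hat Z=O(\la)$ for each word, and that the words of $\mathcal W$ are elliptic at level $\la$ on a self-adjoint cutoff $\chi$. Put $d=d(\mathcal W)$.

(a) For every $\eps>0$, $\|\chi^3\|_Q\ls\la^{\eps-1/(2d)}$.

(b) If $\mathcal W=\{\ad_{e_1}^r\Omega,\ \ad_{e_2}^l\Omega\}$ with $l,r\ge1$, then $\|\chi^3\|_Q\ls\la^{-1/(2d)}$.
\end{proposition}

We first show how this applies. A dyadic decomposition and conjugation by metaplectic operators reduce Theorem \ref{thm sob} to operators
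\[
\mathcal Tf(x)=\la^{(n-1)/2}\int e^{i\la\Phi(x,y)}a(x,y;\la)f(y)\,dy
\]
(\cite{GS1}, \cite[\S\S1.2--1.3]{GS4}). The amplitude is bounded in $C_0^\infty$ and has small support. The canonical relation of $\Phi$ is symplectically equivalent to $\C$, and ellipticity is preserved. A loss of $\kappa$ derivatives corresponds to $\|\mathcal T\|\ls\la^{\kappa-1/2}$.

Write $x=(x',s)$, $y=(y',t)$ with $\det\Phi_{x'y'}\ne0$. Then $\mathcal Tf(s)=\int U(s,t)f(t)\,dt$, where $U(s,t)$ is bounded on $\mathcal H=L^2(\R^{n-1})$ by H\"ormander's theorem for nondegenerate phases. This already gives $\kappa=\frac12$.

Define $p$ by $p(s,t,y',-\Phi_{y'})=\Phi_t$, and extend it to a real $C_0^\infty$ function. In the coordinates $(s,t,y',\eta')$ on the canonical relation, we can take
\[
h=p_s,\qquad V_R=\partial_s,\qquad V_L=\partial_t+H_p .
\]
The last formula holds because, by Hamilton--Jacobi theory, $x$ and $\Phi_{x'}$ are constant along this field, while the derivative of $\Phi_s$ is $p_s$. Let $\op$ denote Weyl quantization with Planck constant $1/\la$ \cite{Z}, and set
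\[
\nabla_1=\partial_s,\qquad\nabla_2=\partial_t+i\la\,\op(p).
\]
Then $\hat\Omega=i\la\,\op(h)$. For every word, $\hat Z=i\la\,\op(z+O(\la^{-1}))$, where $z$ is the corresponding product of $V_R$ and $V_L$ applied to $h$.

Rescale a small square about the base point to $Q$. Let $\chi=\op(\chi_0)$, with $\chi_0$ real, of small support, and equal to 1 near the values of $(y',-\Phi_{y'})$ on the support of $a$. This is a cutoff. By the semiclassical functional calculus, any finite set of words with $z(c^0)\ne0$ is elliptic on $\chi$ at level $\la$, if the supports are small enough. Finally, $w(s,t)=U(s,t)^*g(s)$ satisfies
\begin{equation}\label{w}
|w|+|\nabla_2w|+\la|(1-\chi^3)w|\ls|g(s)|,
\end{equation}
since the leading terms in $\nabla_2w$ cancel by the definition of $p$.

By (\ref{ftc}), $\|\mathcal T\|\ls\|\chi^3\|_Q+\la^{-1}$. Hence Proposition \ref{prop main} gives the upper bound in Theorem \ref{thm sob}(ii), and Theorem \ref{thm sob}(i) for finite $l,r$.

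\subsection{A symbol calculus}

Fix $N$, and assume that for some $\eta\le1$,
\begin{equation}\label{nil}
\hat Z=O(\eta)\quad\hbox{for each word of length }>N.
\end{equation}
Let $\h$ be the span of the words of length $\le N$, with brackets truncated at length $N$. Give it a Euclidean norm for which different bidegrees are orthogonal. We regard elements of $\h$ as linear functions on $\h^*$. Let $L_i$ be the linear vector field on $\h^*$ with $L_iZ=[e_i,Z]$. For $\La\ge1$ and a Schwartz function $a(\xi)=\int_\h\check a(Z)e^{i\xi(Z)}dZ$, define the field
\[
\Op_\La(a)=\int_\h\check a(Z)\,e^{\hat Z/\La}\,dZ .
\]
Then $\Op_\La(a)=O(1)$ and $\Op_\La(a)^*=\Op_\La(\bar a)$. We also allow $a$ to depend smoothly on $(s,t)$. A superscript $R$ indicates that $\hat Z^R$ is used in place of $\hat Z$.

\begin{lemma}\label{lem calc}
Write $\Op=\Op_\La$, and fix $W\in\h$ and $\theta\in C_0^\infty(\R)$. Then:

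(a) $\hat W\Op(a)=\Op(i\La Wa+a')+O(\eta)$, with $a'$ bounded in $\mathcal S$.

(b) $\Op(b)\Op(a)=\Op(ba)+O(\La^{-1})$.

(c) $\theta(-i\hat W/\nu)\Op(a)=\Op(\theta(\La W/\nu)a)+O(\nu^{-1})$ for $\nu\ge\La$.

(d) $[\nabla_1,\Op(a)]=\Op((\partial_s+L_1)a)+O(\La^{-1})$, and similarly for $\nabla_2$.

(e) $\Op(a)$ is a cutoff, and $[\chi,\Op(a)]=O(\La^{-1})$ for every cutoff $\chi$.
\end{lemma}

\begin{proof}
Let $E(Z)=e^{\hat Z/\La}$. Its derivative in the direction $W$ satisfies
\[
\La\,\partial_WE=\Big(\int_0^1e^{\tau\hat Z/\La}\,\hat W\,e^{-\tau\hat Z/\La}\,d\tau\Big)E .
\]
Expand the integrand to order $N$ in $\tau$. By unitarity and (\ref{nil}), the integral is the field of $J(Z/\La)W$ plus $O(\eta\langle Z\rangle^N|W|)$, where $J(Z)=\sum_k\ad_Z^k/(k+1)!$. The matrix $J$ is unipotent on $\h$, so its inverse is polynomial. Hence
\[
\hat WE=\La\,\partial_{J(Z/\La)^{-1}W}E+O(\eta\langle Z\rangle^C|W|).
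\]
The polynomial $\La(J(Z/\La)^{-1}-1)$ has bounded coefficients, so integration by parts gives (a).

By (a), the $\tau$-derivative of $e^{\tau\hat W/\La}\Op(e^{-i\tau W}a)$ is $O(\La^{-1}|W|\langle W\rangle^C)$ for $|\tau|\le1$. Therefore
\[
e^{\hat W/\La}\Op(a)=\Op(e^{iW}a)+O(\La^{-1}|W|\langle W\rangle^C).
\]
Integrating in $W$, over $\h$ or over a line, gives (b) and (c).

Duhamel's formula gives $[\nabla_i,E(Z)]=\partial_{[e_i,Z]}E+O(|Z|/\La)$, and (d) follows. It also gives $[\chi,E(Z)]=O(|Z|/\La)$. With (d), (a) and the adjoint of (a), this proves (e).
\end{proof}

\begin{lemma}\label{lem nondeg}
If $a\in C_0^\infty(R\times\{\Omega\ne0\})$, then $\|\Op_\La(a)\|_R^2\ls\La^{-1}\log(2\La)$.
\end{lemma}

\begin{proof}
We may assume that $I$ is short, $\nabla_1=\partial_s$ and $\nabla_2=\partial_t+G$. Then $\hat\Omega=\partial_sG$. For $s'=s+\sigma$, Taylor's formula gives
\[
G(s',t)-G(s,t)=\sigma\,\hat\Omega_\sigma(s,t)+O(1),\qquad\Omega_\sigma=\sum_k\frac{\sigma^k\ad_{e_1}^k\Omega}{(k+1)!}\in\h .
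\]
For small $\sigma$, $\Omega_\sigma$ does not vanish on the support of $a$.

Let $\nabla_2g=0$, so that $|g|$ depends only on $s$. Put $w=\Op_\La(\bar a)g$ and $u=\Op_\La(\bar a/\Omega_\sigma)g$. By Lemma \ref{lem calc}(d), $|\nabla_2w|+|\nabla_2u|\ls|g|$. By Lemma \ref{lem calc}(a),
\[
\partial_t\langle u(s,t),w(s',t)\rangle=i\La\sigma\langle w(s,t),w(s',t)\rangle+O(|g(s)||g(s')|).
\]
Integrating in $t$, and using the trivial bound when $\La|\sigma|\le1$, we obtain
\[
\Big|\int_J\langle w(s,t),w(s',t)\rangle\,dt\Big|\ls\frac{|g(s)||g(s')|}{1+\La|s-s'|}.
\]
Schur's test now bounds $\int_J|\int_Iw\,ds|^2dt$ as required.
\end{proof}

\subsection{Induction on scales}

We continue to assume (\ref{nil}). Fix $\phi\in C_0^\infty(\h^*)$, equal to 1 for $|\xi|\le1$ and to 0 for $|\xi|\ge2$. Let $\psi(\xi)=\phi(\xi)-\phi(2\xi)$. For an integer $K$, divide $[0,1]$ into $K$ equal intervals $I_i$. The \emph{strips} are the rectangles $I_i\times[0,1]$ and $[0,1]\times I_i$.

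\begin{lemma}\label{lem step}
Let $A=\chi\Op_\La(\psi)$, with $\chi$ a cutoff. Then
\[
\|A\|_Q\le C_0\max_{R'}\|A\|_{R'}+C_K\La^{-1/2}\log(2\La),
\]
where $R'$ runs over the strips and $C_0$ does not depend on $K$.
\end{lemma}

\begin{proof}
We may assume that $\La$ is large in terms of $K$. For $\epsilon=1,2$, let $E_\epsilon\subset\h^*$ be the open set where $K|Z|<|[e_\epsilon,Z]|$ for some word $Z$. If $\xi\ne0$ and $\Omega(\xi)=0$, a shortest word not vanishing at $\xi$ has the form $[e_\epsilon,Z]$ with $Z(\xi)=0$. So $\{\Omega=0\}\cap\operatorname{supp}\psi$ is covered by two compact sets $F_\epsilon\subset E_\epsilon$.

Along an integral curve $\xi(s)$ of $L_1$, each word is a polynomial $P(s)$ of degree $\le N$. The inequality $K|P|<|P'|$ forces $s$ to lie within $N/K$ of a complex root of $P$. So there are at most $C_N$ indices $i$ such that $\xi(s)\in E_1$ for some $s\in\bar I_i$.

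For each $i$ choose a smooth $q_i(s,\xi)$, compactly supported, with $0\le q_i\le1$ and $(\partial_s+L_1)q_i=0$. We require that $q_i=1$ near $\bar I_i\times F_1$, and that $q_i$ be supported on curves which meet $\bar I_i\times E_1$. Then $\sum q_i^2\le C_N$. Put $q=\sum1_{I_i}(s)q_i$.

The function $(C_N+1-\sum q_i^2)^{1/2}$ is a constant plus a $C_0^\infty$ function. So Lemma \ref{lem calc}(b) gives $\sum\Op_\La(q_i)^2\le C_N+2$. If $\nabla_1f=0$, Lemma \ref{lem calc}(d) shows that $\Op_\La(q_i)f$ is within $C_K\La^{-1}|f|$ of the solution of $\nabla_1f_i=0$ which agrees with it at $s=0$. By Cauchy--Schwarz, for any field $B=O_K(1)$ and any interval $J$,
\begin{equation}\label{orth}
\|B\,\Op_\La(q)\|_{[0,1]\times J}\le(C_N+2)^{1/2}\max_i\|B\|_{I_i\times J}+C_K\La^{-1}.
\end{equation}
Construct $\tilde q$ in the same way from $t$, $L_2$ and $F_2$. It satisfies the analogue of (\ref{orth}) for $\Op_\La(\tilde q)B$.

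Now Lemma \ref{lem calc} gives
\begin{align*}
A={}&A\,\Op_\La(q)+\Op_\La(\tilde q)A-\Op_\La(\tilde q)A\,\Op_\La(q)\\
&+\Op_\La\big((1-\tilde q)(1-q)\psi\big)\chi+O_K(\La^{-1}).
\end{align*}
The first three terms are bounded by (\ref{orth}) and its analogue. In the fourth, the symbol is smooth on each square $I_i\times I_j$ and is supported in $\{\Omega\ne0\}$. So (\ref{mult}) and Lemma \ref{lem nondeg} apply to it.
\end{proof}

\begin{lemma}\label{lem ind}
Suppose that the words of $\mathcal W$ have length $\le N$ and are elliptic on a cutoff $\chi$ at level $\nu\ge1$. Then, for dyadic $M\ge1$ and any $\eps>0$,
\[
\|\chi\Op_M(\phi)\|_Q\ls M^\eps\nu^{-1/(2d)},\qquad d=d(\mathcal W).
\]
\end{lemma}

\begin{proof}
Let $\nu_R=\nu\max_{\mathcal W}\alpha^j\beta^k$. By the definition of $d$, we have $\nu_R\ge\nu|R|^d$. Since $d\ge1$, it follows that
\begin{equation}\label{newton}
|R|/\max(1,\nu_R)\le\nu^{-1/d}.
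\end{equation}
Put $b(R,\La)=\|\chi\Op_\La^R(\psi)\|_R$. We prove by induction on dyadic $\La\ge1$ that $b(R,\La)\le B\La^\eps\nu^{-1/(2d)}$ for all $R$, where $B$ is a large constant.

Suppose first that $\La\le c_1\nu_R$, with $c_1$ small. Apply Lemma \ref{lem calc}(c) to the word at which $\nu_R$ is attained, with $\theta$ supported in $(-c,c)$ and equal to 1 near 0. Ellipticity gives $\chi\Op^R_\La(\psi)=O(1/\nu_R)$, and (\ref{newton}) gives the claim.

Otherwise, $|R|/\La\ls\nu^{-1/d}$. If $\La\le4K^N$, the trivial bound $b\ls|R|^{1/2}$ suffices. If $\La>4K^N$, apply Lemma \ref{lem step} on $R$. Passing to a strip $R'$ of $R$ multiplies each word by a factor between $K^{-N}$ and $K^{-1}$, because each word contains both letters. So by Lemma \ref{lem calc}(b),
\[
\Op^R_\La(\psi)=\sum_{\La'}\Op^{R'}_{\La'}(\psi)\,\Op^R_\La(\psi)+O_K(\La^{-1}),
\]
where $\La'$ takes the $O(\log K)$ dyadic values in $[\La K^{-N}/4,\,4\La/K]$. By (\ref{mult}), the last factor can be removed at a cost independent of $K$. Hence
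\[
b(R,\La)\le C_1\log K\,\max_{R',\La'}b(R',\La')+C_K\,\nu^{-1/(2d)}\log(2\La).
\]
Choose $K$ so that $C_1(4/K)^\eps\log K\le\frac12$, and then $B$ large. This closes the induction.

Finally, $\Op_M(\phi)=\Op_1(\phi)+\sum_{2\le\La\le M}\Op_\La(\psi)$. As in the first case, $\chi\Op_1(\phi)=O(1/\nu)$.
\end{proof}

To prove Proposition \ref{prop main}(a), divide $Q$ into squares $R$ of side about $\la^{-\eps}$. After rescaling, (\ref{nil}) holds on each of them for large $N$, and the words of $\mathcal W$ are elliptic at level $\la^{1-C\eps}$, with $C$ depending only on $\mathcal W$. For $M\approx\la^2$ we have $\Op^R_M(\phi)=1+O(\la^{-1})$. Apply Lemma \ref{lem ind} to $\chi^3$ and sum over the $O(\la^{2\eps})$ squares.

\subsection{The endpoint}

We now prove Proposition \ref{prop main}(b). Write the two words as $Z_1=[e_1,W_1]$ and $Z_2=[e_2,W_2]$. Give the bidegree $(j,k)$ the weight $lj+rk$. Then $Z_1$ and $Z_2$ both have weight $D=lr+l+r$, and $d=D/(l+r)$.

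Call a word \emph{light} if its weight is less than $D$. There are finitely many light words. The point $(d,d)$ is interior to the segment joining the bidegrees of $Z_1$ and $Z_2$. So there is $\gamma=\gamma(l,r)>0$ such that
\begin{equation}\label{gain}
\frac1{2d(\{Z_1,Z_2,Z\})}\ge\frac1{2d}+2\gamma\qquad\hbox{for every light word }Z.
\end{equation}

For dyadic $\delta$, tile $Q$ by rectangles $R$ with sides $\alpha=\delta^l$, $\beta=\delta^r$. Put $\La=\la\delta^D$, so that
\[
|R|^{1/2}\La^{-1/(2d)}=\la^{-1/(2d)}.
\]
We write $\Op^\delta$ for $\Op^R$. Let $\delta$ range from $\delta_0$, where $1\le\La<2^D$, to $\delta_1\approx\la^{-\eps}$. Here $\eps$ is small in terms of $l,r$, and we may assume that $\la$ is large. Choose $N$ so that the rescaled words satisfy (\ref{nil}) with $\eta=\la^{-1}$.

If $Z$ is not light, then $\|\hat Z^R\|\le C_Z\La$. Let $\mathcal K\subset\h^*$ be the compact set where the light words vanish and the other words satisfy $|Z|\le C_Z$.

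\begin{lemma}\label{lem gain}
If $a\in C_0^\infty(\h^*\setminus\mathcal K)$ and $M\ge\La$, then for any $\eps'>0$,
\[
\|\chi\Op^\delta_M(a)\|_R\ls M^{\eps'}\La^{-2\gamma}\la^{-1/(2d)}.
\]
\end{lemma}

\begin{proof}
By a partition of unity there are two cases. In the first, $|Z|>C_Z$ on $\operatorname{supp}a$ for a word which is not light. Then $\Op^\delta_M(a)=O(1/M)$ by Lemma \ref{lem calc}(c), and this suffices.

In the second, a light word $Z$ has a fixed strict sign on $\operatorname{supp}a$. By Lemma \ref{lem calc}(c),(e), the words $Z,Z_1,Z_2$ are elliptic at level $\La$ on the cutoff $\chi'=\chi\Op^\delta_M(a)$. Also $\chi'=\chi'\Op^\delta_{M'}(\phi)+O(1/M)$ for a dyadic $M'\approx M$. Apply Lemma \ref{lem ind} and (\ref{gain}).
\end{proof}

Let $\phi_1\in C_0^\infty(\h^*)$ equal 1 on a large ball, and put $\Pi_\delta=\Op^\delta_\La(\phi_1)$. Replacing $\delta$ by $2\delta$ multiplies $\hat Z^R/\La$ by $2^{lj+rk-D}$. Hence $\Pi_{2\delta}-\Pi_\delta=\Op^\delta_\La(b)$, for a fixed $b\in C_0^\infty(\h^*\setminus\mathcal K)$. We insert
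\begin{equation}\label{dec}
1=\Pi_{\delta_0}+\sum_{\delta_0\le\delta<\delta_1}\Op^\delta_\La(b)+(1-\Pi_{\delta_1})
\end{equation}
between $\chi^2$ and $\chi$.

Up to $O(\la^{-1})$, the last term is a sum of $O(\log\la)$ fields $\Op_M^{\delta_1}(\phi_1-\phi_1(2\,\cdot))$ with $\La\le M\ls\la^2$. At $\delta_1$ there are $O(\la^{(l+r)\eps})$ rectangles, and $\La\approx\la^{1-D\eps}$. By Lemma \ref{lem gain} and (\ref{mult}), this term contributes $O(\la^{-1/(2d)})$ if $\eps$ and $\eps'$ are small.

For the other terms we need orthogonality between the rectangles. It comes from a positive commutator argument of Kato--Putnam type \cite{K}. Put
\[
P_1=1+\frac{\hat W_1^R}\La=1+\frac{\hat W_1}{\la\alpha},\qquad P_2=1+\frac{\hat W_2^R}\La=1+\frac{\hat W_2}{\la\beta}.
\]
These have inverses of norm at most 1, since the $\hat W_i$ are skew-adjoint.

\begin{lemma}\label{lem kato}
If $\nabla_1f=0$, $\int|f|^2dt=1$ and $f_1=P_1^{-1}\chi f$, then
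\[
\iint_Q\big(|f_1|^2+\alpha^2|\nabla_1f_1|^2\big)\ls\alpha .
\]
\end{lemma}

\begin{proof}
Since $\alpha\nabla_1f_1=-P_1^{-1}\la^{-1}\hat Z_1f_1+\alpha P_1^{-1}[\nabla_1,\chi]f$, it suffices to bound $\iint|f_1|^2$. Assume that $\nabla_1=\partial_s$. Let $B=\pm i\hat W_1/(\la\alpha)$, with the sign from the ellipticity of $Z_1$, and let $B'=\partial_sB$. As $\la\alpha^2\ge\La\ge1$, we have
\[
B'=O(1/\alpha),\qquad[B,B']=O(1),\qquad[B,\chi]=O(\alpha).
\]
From $\arctan B=\int_0^\infty e^{-\tau}\tau^{-1}\sin(\tau B)\,d\tau$ and Duhamel's formula,
\[
\partial_s\arctan B=(1+B^2)^{-1}B'+O(1)=(P_1^{-1})^*B'P_1^{-1}+O(1).
\]
Also $f_1=\chi P_1^{-1}f+O(\alpha|f|)$. By ellipticity, the component of $f_1$ in the spectral subspace $B'\le c/\alpha$ is therefore $O(\alpha|f|)$. It follows that
\[
\partial_s\langle(\arctan B)\chi f,\chi f\rangle\ge\frac c\alpha|f_1|^2-C|f|^2 .
\]
Now integrate over $Q$, using the boundedness of $\arctan$.
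\end{proof}

The same estimate, with $\beta$ and $\nabla_2$, holds for $g_1=P_2^{-1}\chi g$ when $\nabla_2g=0$. We have
\[
\langle\chi^2\Op^\delta_\La(b)\chi f,g\rangle=\langle\tilde Af_1,g_1\rangle,\qquad\tilde A=P_2^*\chi\Op^\delta_\La(b)P_1 .
\]
Use Lemma \ref{lem calc}(a) on each side, with $\|P_2\|\eta\ls1$ and $[P_2^*,\chi]=O(\La^{-1})$. This gives
\[
\tilde A=\chi\Op_\La^\delta\big((1-iW_2)(1+iW_1)b\big)+O(\La^{-1}).
\]
So $\|\tilde A\|_R\ls\La^{-\gamma}\la^{-1/(2d)}$ by Lemma \ref{lem gain}. Apply (\ref{ftc}) on each $R$, and sum by Cauchy--Schwarz and Lemma \ref{lem kato}:
\[
\|\chi^2\Op^\delta_\La(b)\chi\|_Q\ls|R|^{-1/2}(\alpha\beta)^{1/2}\max_R\|\tilde A\|_R\ls\La^{-\gamma}\la^{-1/(2d)} .
\]
This is summable over $\delta$. The same argument applies to $\Pi_{\delta_0}$, where the trivial bound $\|\tilde A\|_R\ls|R|^{1/2}\approx\la^{-1/(2d)}$ suffices. All terms of (\ref{dec}) are now estimated, and Proposition \ref{prop main} is proved.

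\subsection{One-sided conditions}

By taking adjoints, we may assume that $V_L^lh(c^0)\ne0$, with no condition on $\pr$. We must show that $\|\mathcal T\|^2\ls\la^{-1/(l+1)}$. For $l=1$ this is the one-sided fold theorem of \cite{GS1}, so let $l\ge2$.

With $w$ as in (\ref{w}), $\mathcal T^*g(t)=\int w(s,t)\,ds$. By Schur's test it suffices to prove that
\begin{equation}\label{vdc}
\Big|\int\langle w(s',t),w(s,t)\rangle\,dt\Big|\ls\mu^{-1/(l+1)}|g(s)||g(s')|
\end{equation}
when $\mu=\la(s-s')\ge1$.

Fix $s,s'$. On a small square in new variables $(\sigma,\tau)$, with $t=\sigma+\tau$, consider the new pair
\[
\nabla_1=\partial_\sigma+i\la\,\op(p(s',t)),\qquad\nabla_2=\partial_\tau+i\la\,\op(p(s,t)).
\]
Since $p(s,t)-p(s',t)=(s-s')(h+O(s-s'))$, a word of length $k+1$ now gives
\[
\hat Z=i\mu\,\op\big(V_L^kh+O(|s-s'|+\la^{-1})\big).
\]
Thus all words are $O(\mu)$, $\chi$ is still a cutoff, and $\ad_{e_1}^{l-1}\Omega$ and $\ad_{e_2}^{l-1}\Omega$ are elliptic on $\chi$ at level $\mu$. Their Newton distance is $(l+1)/2$, so Proposition \ref{prop main}(b) gives $\|\chi^3\|\ls\mu^{-1/(l+1)}$ on this square.

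Apply (\ref{ftc}) to $\zeta(\tau)w(s',\sigma+\tau)$ and $w(s,\sigma+\tau)$, where $\zeta$ is a bump function of integral one. With (\ref{w}), this yields (\ref{vdc}), and the admissibility statement in Theorem \ref{thm sob}(i) is proved in all cases.

\subsection{Lower bounds}

Return to the pair $\nabla_1,\nabla_2$ of Sec.~\ref{sec red}. Put the base point at $s=t=0$, $(y',\eta')=\rho_0$, and assume that the amplitude is elliptic there. Given $1\le d_1<d$ and small $\eps>0$, we show that $\|\mathcal T\|\gtrsim\la^{-1/(2d_1)-\eps}$ for large $\la$.

Separating $(d_1,d_1)$ from the Newton polygon, we find $\alpha=\la^{-k_1}$, $\beta=\la^{-k_2}$ and $0<c\le k_1+k_2$, with $k_1,k_2>0$, such that $\alpha\beta=\la^{-1/d_1}$ and $\alpha^j\beta^k\le\la^{-1-c}$ on the polygon. Let $R=[0,\alpha]\times[0,\beta]$, and choose $N$ so that the rescaled words satisfy (\ref{nil}) with $\eta=\la^{-n}$. For $Z\in\h$ we have, at $s=t=0$, $\hat Z^R=i\la\,\op(z)$, where
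\[
z=O(\la^{-c}|Z|)\ \hbox{ with all derivatives},\qquad\la z(\rho_0)=O(\la^{-c}|Z|).
\]
The second bound holds for the words in the polygon by the choice of $\alpha,\beta$. For the others it holds because their principal symbols vanish at $\rho_0$.

We first find an approximate null vector for all the $\hat Z^R(0,0)$. Let $v_0$ be the Gaussian coherent state at $\rho_0$. Put
\[
m(Z)=\langle e^{\hat Z^R}v_0,v_0\rangle,\qquad\varrho(Z)=\la^{1/2}|dz(\rho_0)|,
\]
and suppose that $|Z|\le\la^\eps$. If $\varrho\le\la^\eps$, Duhamel's formula, comparing $z$ with its linear part at $\rho_0$, gives
\[
m(Z)=e^{-\varrho^2/4}+O(\la^{3\eps-c}).
\]
If $\varrho>\la^\eps$, the time one flow of $z$ moves $\rho_0$ by at least $\frac12\la^{\eps-1/2}$. A coherent state evolved for unit time stays within $\la^{(\eps-1)/2}$ of its classical trajectory, up to $O(\la^{-\infty})$ \cite{CR}. So in this case $m(Z)=O(\la^{-\infty})$.

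Let $\check a_0$ be the standard Gaussian density on $\h$. Since $\varrho^2$ is a quadratic form of rank at most $2n-2$,
\[
\mathcal I(\tau):=\int e^{-\tau\varrho^2/4}\,\check a_0\,dZ=\prod_{i=1}^{2n-2}(1+\tau\sigma_i)^{-1/2},\qquad0\le\sigma_i\ls\la .
\]
Thus $\mathcal I(1)\gtrsim\la^{1-n}$. The set $\{\varrho\le\la^\eps\}$ has Gaussian measure $\ls\mathcal I(\la^{-2\eps})\le\la^{(2n-2)\eps}\mathcal I(1)$. So if $(2n+1)\eps<c$, the errors are negligible, and
\[
|\Op^R_1(a_0)v_0|\ge\Big|\int m\,\check a_0\,dZ\Big|\gtrsim\la^{1-n}.
\]

Suppose that some word of length $\le N$ multiplies the norm of $\Op_1^R(a_i)v_0$ by more than $\la^\eps$. Lemma \ref{lem calc}(a) then gives a symbol $a_{i+1}$, bounded in $\mathcal S$, with
\[
|\Op_1^R(a_{i+1})v_0|\ge\tfrac12\la^\eps|\Op_1^R(a_i)v_0|.
\]
These norms are bounded independently of $\la$, so the process stops within $n/\eps$ steps. Normalizing the last vector, we obtain a unit vector $v$, microlocalized at $\rho_0$, with $|\hat Z^R(0,0)v|\le\la^\eps$ for all words of length $\le N$.

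Let $f(t)$ solve $\nabla_2f=0$ on $s=0$, with $f(0)=v$. Apply Gronwall's inequality to $\sum|\hat Z^Rf|$, summed over these words, first in $t$ and then in $s$. By (\ref{nil}), it gives $|\hat\Omega^Rf|\ls\la^\eps$ on $R$. Since $\partial_s\nabla_2f=\hat\Omega f$, we get $|\nabla_2f|\ls\la^\eps/\beta$. By (\ref{w}), the same bound holds for $\partial_t(Uf)$.

Hence $U(s,t)f(t)=U(s,0)v+o(1)$ for $0\le s\le\alpha$ and $0\le t\le\beta'=\la^{-2\eps}\beta$. By ellipticity, $|U(s,0)v|\gtrsim1$. Testing $\mathcal T$ on $1_{[0,\beta']}f$ gives
\[
\|\mathcal T\|\gtrsim(\alpha\beta')^{1/2}=\la^{-1/(2d_1)-\eps}.
\]
Letting $d_1\to d$ and $\eps\to0$ completes the proof of Theorem \ref{thm sob}.

\end{document}
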